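\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\St}{\Omega\mathcal{M}_3}
\newcommand{\dlog}{d\log}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\title[Teichm\"uller curves in genus three]{The Kenyon-Smillie equation and the algebraically primitive Teichm\"uller curves in genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are exactly three algebraically primitive Teichm\"uller curves in genus three. They are generated by the double regular heptagon, the regular $14$-gon and the Kenyon-Smillie $(2,3,4)$-triangle. Hence the pencil of quartics computed by Costantini and Kappes is the only non-hyperelliptic example. The proof uses the expansion of periods at a cusp up to first order and needs no computer search.
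\end{abstract}

\maketitle

\section{Introduction}

A Teichm\"uller curve generated by a translation surface $(X,\omega)$ of genus $g$ is \emph{algebraically primitive} if its trace field has degree $g$. Three such curves are known in genus three. Two come from regular polygons and are due to Veech \cite{Ve}. The third was found by Kenyon and Smillie \cite{KS} by unfolding the triangle with angles $(\frac{2\pi}9,\frac{3\pi}9,\frac{4\pi}9)$.

Bainbridge, Habegger and M\"oller \cite{BHM} proved that there are only finitely many such curves in genus three. Their bounds are too large for a computer search, and in one locus their proof is not effective. We show that the known list is complete.

\subsection*{The equation.}
Costantini and Kappes \cite[Theorem 1.1]{CK} computed the universal family over the Kenyon-Smillie curve from its flat geometry. We show that their equation already follows from algebraic primitivity, once hyperelliptic families are set aside.

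\begin{thm}\label{thm:eq}
Let $C\to\mathcal M_3$ be any algebraically primitive Teichm\"uller curve that is not contained in the hyperelliptic locus. Then $C$ is the Kenyon-Smillie curve. Thus, away from its orbifold point, its universal family is
\[
\begin{split}
X^4+t\,(&X^4-3X^3Y+6X^3Z-3X^2Y^2-6X^2YZ+6X^2Z^2+4XY^3\\
&-6XY^2Z-6XYZ^2+XZ^3+3Y^4+3Y^3Z)=0,\qquad t\neq0,1,\infty .
\end{split}
\]
\end{thm}

\subsection*{The classification.}
Theorem~\ref{thm:eq} is part of the following result.

\begin{thm}\label{thm:main}
There are exactly three algebraically primitive Teichm\"uller curves in genus three. They are generated by
\begin{enumerate}[(i)]
\item the double regular heptagon in $\St(4)^{\mathrm{hyp}}$,
\item the regular $14$-gon in $\St(2,2)^{\mathrm{hyp}}$,
\item the Kenyon-Smillie surface in $\St(3,1)$.
\end{enumerate}
There are none in $\St(4)^{\mathrm{odd}}$, $\St(2,2)^{\mathrm{odd}}$, $\St(2,1,1)$ and $\St(1,1,1,1)$.
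\end{thm}

These are all seven components of strata in genus three \cite{KZ}. One of them was settled before: Winsor \cite{Wi} proved that the $14$-gon generates the only algebraically primitive Teichm\"uller curve in $\St(2,2)^{\mathrm{hyp}}$ (see also \cite[Theorem~1.1]{Lee1}). We quote this result and treat the other six components. Uniqueness of the heptagon in its component was conjectured in \cite{BM}.

\begin{cor}
If a Veech surface of genus three has a cubic trace field, this field is $\QQ(\cos\frac{2\pi}7)$ or $\QQ(\cos\frac{2\pi}9)$.
\end{cor}

\subsection*{Relations at a cusp.}
Real multiplication and the torsion condition say that certain periods are constant along $C$. We expand these periods at a cusp. The constant terms give multiplicative relations among the positions of the nodes. The next terms give \emph{linear} equations for the plumbing coefficients of the cylinders of smallest modulus. These equations force moduli to coincide and determine the twists. They take the place of the height bounds in \cite{BHM}.

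\subsection*{Structure of the paper.}
Section~\ref{sec:prelim} recalls the facts that we use, and Section~\ref{sec:rel} derives the relations at a cusp. Section~\ref{sec:31} treats the stratum of the Kenyon-Smillie curve. Section~\ref{sec:several} excludes three components with several zeros. Section~\ref{sec:min} treats the minimal stratum and completes the proofs.

\subsection*{Notes and references.}
Applying the torsion condition at a cusp goes back to McMullen \cite{Mc}. Bainbridge and M\"oller \cite{BM} found the cross-ratio equation, our Corollary~\ref{cor:H}(b), and proved finiteness in $\St(3,1)$. From \cite{BHM} we take the use of the Harder-Narasimhan filtration of \cite{YZ}, and the idea that torsion constrains the moduli of cylinders. Other finiteness theorems are in \cite{MW} and \cite{EFW}.

Lee has classified the algebraically primitive curves in $\Omega\mathcal M_g(g-1,g-1)^{\mathrm{hyp}}$ for $g\ge3$ \cite{Lee1} and in $\Omega\mathcal M_g(2g-2)^{\mathrm{hyp}}$ for $g\geq5$ \cite{Lee2}. Formula \eqref{eq:dual} in the hyperelliptic case, and the observation that the trace field is then Galois, appear in his papers. Plumbing expansions of periods are developed in \cite{Fay,HN}. They were applied to Teichm\"uller curves with a zero Lyapunov exponent in \cite{ABN}.

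We do not classify the curves with quadratic trace field. Nor do we decide whether the Kenyon-Smillie curve belongs to a series of unbounded genus.

\section{Preliminaries}\label{sec:prelim}

Throughout, $C$ is an algebraically primitive Teichm\"uller curve generated by $(X,\omega)$ of genus three, and $K$ is its trace field. The conjugates of $\lambda\in K$ are $\lambda^{(1)}=\lambda$, $\lambda^{(2)}$, $\lambda^{(3)}$, and $\tilde K$ is the Galois closure. In formulas with three indices, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.

\subsection{Real multiplication and torsion}
By \cite{Mo1}, the field $K$ is totally real and $H^1(X,\RR)=V_1\oplus V_2\oplus V_3$. The planes $V_j$ are Galois conjugate, symplectically orthogonal and invariant under the affine group. At every point of $C$, the plane $V_j$ is spanned by the real and imaginary parts of a holomorphic form $\omega_j$, with $\omega_1=\omega$.

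By \cite{Mo2}, the difference of two zeros of $\omega$ is torsion in the Jacobian. So a rational $1$-chain $D$ with boundary in the zeros has the same periods as a unique class $[D]\in H_1(X,\QQ)$. This class is locally constant along $C$.

\subsection{Cusps}
See \cite{Ve,BM,BHM} for the following description. The direction of any saddle connection decomposes $X$ into cylinders with commensurable moduli. We call this direction horizontal. Making the cylinders infinitely long gives a cusp of $C$, with a stable curve $X_0$ all of whose components are rational.

Let $G$ be the dual graph of $X_0$. Its edges are the cylinders, and its vertices are the connected components of the union of the horizontal saddle connections. It has no separating edge. Each edge $e$ has two \emph{branches} $a,a'$, which are poles of $\omega$. A component whose zeros have total order $k$ has $k+2$ branches.

A \emph{flow} is an element $\gamma$ of $H_1(G)$, that is, a family of numbers $\gamma_a=-\gamma_{a'}$ with sum zero at each vertex. It determines a stable form $\alpha_\gamma$ with residues $\gamma_a$. We write $\gamma_e$ when a branch of $e$ has been chosen. After scaling $\omega$, its residues form a flow $c$ with values in $K$. The $|c_e|$ are proportional to the circumferences, and horizontal lines are level curves of $\re\int\omega$. Moreover $\omega_j=\alpha_{c^{(j)}}$, and the $c^{(j)}$ form a basis of $H_1(G,\RR)$.

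It follows that any rational linear relation among the $c_e$ holds for all flows. We refer to this as \emph{independence}. If two cylinders $e,f$ are not homologous, then $c_e/c_f$ is irrational. So its square generates $K$, and the function
\[x=\omega_2/\omega_1\]
takes different values at the two nodes.

Choose coordinates $u_a$ at the branches with $\omega=c_a\,du_a/u_a$. Near the cusp, $C$ is parametrized by the surfaces $X_q$ obtained by gluing
\[u_au_{a'}=A_eq^{m_e}.\]
Here $A_e\neq0$, and the $m_e$ are positive integers proportional to the moduli. The form $\alpha_\gamma$ extends to $X_q$ with the same periods on the core curves. Put
\[n_e=1/m_e,\qquad \langle\gamma,\gamma'\rangle=\sum_e m_e\gamma_e\gamma'_e .\]
The multitwist preserves the planes $V_j$, so the $c^{(j)}$ are orthogonal for this pairing.

For other local coordinates $z$, $z'$ at $a$, $a'$, the \emph{plumbing coefficient} is
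\[T_e=A_e\frac{dz}{du_a}(a)\frac{dz'}{du_{a'}}(a').\]
An edge is \emph{minimal} if $m_e$ is minimal. We set $T_e^*=T_e$ for minimal edges and $T_e^*=0$ for the others. We note two consequences of the construction.

\begin{itemize}
\item If all edges are minimal, then $C$ is determined by $(X_0,\omega)$ and the ratios of the $T_e$.
\item An involution of $X_0$ that exchanges the two branches of every node extends to $X_q$. It negates every $\alpha_\gamma$, so it is hyperelliptic.
\end{itemize}

\subsection{Harder-Narasimhan filtration}
In $\St(4)^{\mathrm{hyp}}$, $\St(4)^{\mathrm{odd}}$, $\St(3,1)$ and $\St(2,1,1)$, let $P$ be the multiple zero. By \cite[Section 4]{BHM} we can number the embeddings so that
\begin{equation}\label{eq:HN}
\omega_2(P)=0\quad\text{along $C$, including the cusps.}
\end{equation}
Here is the reason. The sums of Lyapunov exponents are $\frac95,\frac85,\frac74,\frac{11}6$ by \cite{CM}. Relative to the bundle spanned by $\omega$, one of the other two eigenform bundles therefore has degree at least $\frac25,\frac3{10},\frac38,\frac5{12}$. The cotangent line at $P$ has degree $\frac15,\frac15,\frac14,\frac13$, so evaluation at $P$ vanishes on that bundle.

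Consider an irreducible cusp with $P=\infty$ and branches $z_i^\pm$ of residue $\pm c_i$. Then $\sum c_i^{(j)}(z_i^+-z_i^-)=0$ for $j=1,2$. By orthogonality,
\begin{equation}\label{eq:dual}
z_i^+-z_i^-\ \propto\ m_ic_i^{(3)},
\end{equation}
where $\propto$ means equality up to a nonzero factor independent of the index.

\section{Relations at a cusp}\label{sec:rel}

\subsection{The constant term}
For a chain $D$, let $D_a$ be the net number of times that it crosses the cylinder $e$ from $a$ to $a'$. We define $\langle D,\gamma\rangle$ using these crossing numbers.

\begin{lem}\label{lem:height}
There are real numbers $t_j(q)$ such that
\[\re\int_D\omega_j=t_j(q)\langle D,c^{(j)}\rangle\]
for every rational chain $D$ on $X_q$ with boundary in the zeros of $\omega$. If $\langle D,c\rangle=0$, then $[D]$ is a rational combination of core curves.
\end{lem}

\begin{proof}
For $j=1$ the formula says that the heights are proportional to $m_e|c_e|$. Hence the cohomology class $\langle\cdot,c\rangle$ lies in $V_1$, and its conjugate $\langle\cdot,c^{(j)}\rangle$ lies in $V_j$. The classes in $V_j$ that vanish on the core curves form a line, which contains $\re\omega_j$. This proves the formula for cycles.

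In general $\langle D-[D],c\rangle=0$, and we conjugate this relation. If $\langle D,c\rangle=0$, the crossing numbers of $[D]$ form a flow orthogonal to all $c^{(j)}$. So they vanish, and $[D]$ lies in the Lagrangian spanned by the core curves.
\end{proof}

For a real flow $\gamma$, let $U_\gamma=\re\int\alpha_\gamma$ on each component of $X_0$. By the lemma we can normalize it to vanish at all zeros of $\omega$. At a branch $z=z_a$ put
\[k_a(\gamma)=\lim_{z\to z_a}\bigl(U_\gamma-\gamma_a\log|z-z_a|\bigr).\]
If $\infty$ is a zero of $\omega$, then $k_a(\gamma)=\sum_{b\ne a}\gamma_b\log|z_a-z_b|$, summed over the branches of that component.

\begin{prop}\label{prop:H}
For each real flow $\gamma$, the numbers
\[H(\gamma)_a=n_e\bigl(\gamma_a\log|T_e|+k_a(\gamma)-k_{a'}(\gamma)\bigr)\]
form a flow. The $c^{(j)}$ are eigenvectors of $H$.
\end{prop}

\begin{proof}
Let $D$ join two zeros and cross only the cylinder $e$, from $a$ to $a'$. Splitting $D$ in the middle of the cylinder gives
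\[n_e\re\int_D\alpha_\gamma=\gamma_a\log|q|+H(\gamma)_a+o(1).\]
For $\gamma=c^{(j)}$ the left side is $t_j(q)c^{(j)}_a$. Both claims follow.
\end{proof}

\begin{cor}\label{cor:H}
\begin{enumerate}[(a)]
\item Suppose that $H(\gamma)\in\RR\gamma+\ell\,H_1(G,\QQ)$ for a nonzero rational flow $\gamma$ and some $\ell\in\RR$. Then $H$ is a scalar plus $\ell$ times a rational endomorphism.
\item Let $\gamma_1,\gamma_2,\gamma_3$ be an orthogonal basis of cycles. Put $s_i=\langle c,\gamma_i\rangle$ and $\Omega_{jk}=\langle H\gamma_j,\gamma_k\rangle$. If $\sum b_i/s_i=0$ with $b_i\in\QQ$, then $\sum b_i\Omega_{jk}=0$.
\end{enumerate}
\end{cor}

\begin{proof}
The endomorphisms with eigenvectors $c^{(j)}$ form the algebra $K\otimes\RR$, and $H_1(G,\QQ)$ is one-dimensional over $K$. So evaluation at $\gamma$ is an isomorphism defined over $\QQ$, which gives (a). For (b), the matrix $\Omega$ is a real combination of the three conjugates of the matrix $(s_js_k)$.
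\end{proof}

\subsection{The first order term}
For zeros $P,Q$ of $\omega$, let $\eta_{PQ}$ be the form on the normalization of $X_0$ with the following simple poles and no others. It has residues $1,-1$ at $P,Q$, and opposite residues at the two branches of each node. The latter are fixed by requiring them to be orthogonal to all flows. Thus they are the currents in an electrical network with resistances $m_e$. They are rational, and they vanish if $P$ and $Q$ lie on the same component.

\begin{prop}\label{prop:first}
Let $f=\alpha/\omega$ and $g=\eta/\omega$, where one of the following holds.
\begin{enumerate}[(a)]
\item $\alpha=\alpha_\gamma$ for any flow $\gamma$, and $\eta$ is a linear combination of the forms $\eta_{PQ}$.
\item Condition \eqref{eq:HN} holds and $\alpha=\omega_2$. The form $\eta$ is $dz$ on the component of $P=\infty$ and zero on the others.
\item $\alpha=\omega_2$ and $\eta=\omega_3$.
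\end{enumerate}
Then for every $m<2\min m_e$,
\[\sum_{e\,:\,m_e=m}c_e^2\,T_e\,\bigl(f'(a)g'(a')+f'(a')g'(a)\bigr)=0 .\]
The derivatives are taken in the coordinates that define $T_e$.
\end{prop}

\begin{proof}
The terms do not depend on the coordinates, so we use the $u_a$. Glue with independent parameters $u_au_{a'}=\tau_e$. Extend $\alpha$ and $\eta$, keeping their periods on the core curves and their principal parts at the zeros of $\omega$. Away from the nodes the extensions differ from $\alpha$ and $\eta$ by $O(\max|\tau_e|)$, see \cite{Fay,HN}.

In cases (a) and (c) put $\Phi=\int_D\alpha$, where the boundary and the crossing numbers of $D$ are given by the residues of $\eta$. In case (b) let $\Phi$ be the value of $\alpha$ at $P$. On the cylinder $e$ write
\[\alpha=\sum_k\alpha_ku_a^k\frac{du_a}{u_a},\qquad \eta=\sum_k\eta_ku_a^k\frac{du_a}{u_a}.\]
Varying $\log\tau_e$ reglues the core curve by the vector field $u_a\partial/\partial u_a$. The derivative of $\alpha$ has no periods on the core curves, and it jumps across this one by $\pm d\sum\alpha_ku_a^k$. The bilinear relations for this derivative and $\eta$ give Rauch's variational formula \cite{Ra}
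\[\tau_e\frac{\partial\Phi}{\partial\tau_e}=\pm\sum_k\alpha_k\eta_{-k},\]
with a sign independent of $e$. Since $u_{a'}=\tau_e/u_a$, the sum equals
\[\alpha_0\eta_0+c_e^2\tau_e\bigl(f'(a)g'(a')+f'(a')g'(a)\bigr)+O(\max|\tau_e|^2).\]

Now $\Phi$ is constant along $\tau_e=A_eq^{m_e}$. In case (a) this is Lemma~\ref{lem:height}, and in case (b) it is \eqref{eq:HN}. In case (c) we can take $D$ dual to a class in $V_3$, and then $\Phi=0$. In all cases $\sum_em_e\alpha_0\eta_0=0$. The claim is the vanishing of the coefficient of $q^m$ in $q\,d\Phi/dq$.
\end{proof}

We will often use that $g'(a)=h(a)/c_a$ when $\eta=h\,dz$ is holomorphic at $a$.

\subsection{Components of the stable curve}
Call two branches of a component $Z$ \emph{linked} if some cycle of $G$ passes through $Z$ exactly once, along these two. Every class of linked branches has at least two elements, and its residues sum to zero.

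\begin{lem}\label{lem:comp}
\begin{enumerate}[(a)]
\item If $0,\infty\in Z$ are zeros of $\omega$, the ratio of two linked branches is a root of unity.
\item If $Z$ contains at least three zeros, they lie on a circle, and each class consists of two mirror images in this circle.
\item If the zeros on $Z$ are $0$ and $\infty$, both simple, we can scale the four branches to be roots of unity. Their residues alternate in sign around the circle, and every horizontal saddle connection on $Z$ joins $0$ to $\infty$.
\item Suppose that $X_0$ has exactly three components $Z,L_1,L_2$, with $4,3,3$ branches. Then two edges $1,2$ join $Z$ to $L_1$, two edges $3,4$ join $Z$ to $L_2$, and one edge $5$ joins $L_1$ to $L_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Apply Lemma~\ref{lem:height} to a path in $Z$ from $0$ to $\infty$, and integrate the form of the cycle.

(b) By (a), the function $|z-z_a|/|z-z_b|$ of a linked pair takes the same value at all zeros. So the zeros lie on a circle in which $z_a,z_b$ are mirror images.

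(c) If all four branches are linked, the first claim is (a). Otherwise they are $\rho_le^{\pm i\theta_l}$ with residues $\pm c_l$ and $\theta_l\in\pi\QQ$, for $l=1,2$. The zeros give $\sum c_l\rho_l^{\pm1}\sin\theta_l=0$, so $\rho_1=\pm\rho_2$. In both cases $\omega$ is real and nonzero along the unit circle. So $\re\int\omega$ runs monotonically through $\RR$ between consecutive poles. Hence the residues alternate, and four saddle connections cross the circle. By symmetry each of them joins $0$ to $\infty$.

(d) The only other graph without separating edges has a loop $\gamma$ at $Z$, one edge from $Z$ to each $L_i$, and two edges from $L_1$ to $L_2$. The flow $H(\gamma)$ vanishes on the last two edges, hence on all four. So $U_\gamma$ vanishes at the two remaining branches $w_1,w_2$ of $Z$. Put the branches of the loop at $0,\infty$. Then $w_1$, $w_2$ and the zeros on $Z$ lie on a circle centered at $0$. Along it $dz/z$ is imaginary and $\dlog\frac{z-w_1}{z-w_2}$ is real. So $\omega$ has no zero on this circle, a contradiction.
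\end{proof}

\begin{lem}\label{lem:roots}
Let $\zeta\ne1$ be a root of unity of order $n$. If all conjugates of $\zeta+\zeta^{-1}$ exceed $-\frac43$, then $n\in\{3,4,6,10,14\}$. If they all exceed $-1$, then $n\in\{4,6,10\}$.
\end{lem}

\begin{proof}
Clearly $n>2$. Some conjugate of $\zeta$ has argument $\pi(1-\frac1n)$, $\pi(1-\frac2n)$ or $\pi(1-\frac4n)$, according as $n$ is odd, $0$ modulo $4$ or $2$ modulo $4$.
\end{proof}

\section{The stratum of the Kenyon-Smillie curve}\label{sec:31}

In this section $\operatorname{div}\omega=3P+Q$. We first show that $P-Q$ has order three. This then determines the irreducible cusp.

\subsection{Reducible cusps}
Here $Q$ lies on a component $L$ that is joined by three edges to the component $Z$ of $P$, and $Z$ carries a loop.

\begin{lem}\label{lem:31}
The three edges between $Z$ and $L$ have equal moduli.
\end{lem}

\begin{proof}
On $Z$ put $P=\infty$ and the branches of the loop at $\pm1$. Then
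\[\omega\propto\frac{dz}{(z^2-1)p(z)},\qquad p(z)=\prod_{i=1}^3(z-z_i),\qquad p(1)=p(-1).\]
By \eqref{eq:HN}, $x$ is an affine function of $z^2$ on $Z$. It is also a coordinate on $L$ with $Q=\infty$. So we may place the branches of $L$ at the points $z_i^2$.

We claim that $z_i\in\tilde K$. The values of $x$ at the nodes lie in $\tilde K$, so the ratios of the numbers $z_i^2-1$ do too. By the formula for the residues, the same holds for the ratios of the $p'(z_i)$. It then holds for the $z_j-z_k$, and so for the $z_j+z_k$. Thus all $z_i$ lie in $\kappa\tilde K$ for some $\kappa$. The equation $p(1)=p(-1)$ says that $\sum z_jz_k=-1$. So $\kappa^2\in\tilde K$ and $p(1)\in\kappa\tilde K$. Comparing the residues at $1$ and $z_i$ gives $\kappa\in\tilde K$.

Put $w_i=(z_i+1)/(z_i-1)$. These are distinct elements of $\tilde K\smallsetminus\{1\}$ with product $1$. Let $\gamma$ be the loop. Since $H(\gamma)$ is a flow, $\sum n_i\log|w_i|=0$. Suppose that the $n_i$ are not all equal. Then
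\[w_i=\pm u^{a_i},\qquad u\in\tilde K,\quad u>1,\]
with coprime integers $a_i$ of sum zero. Corollary~\ref{cor:H}(a) applies with $\ell=\log u$.

Apply $H$ to the cycle through two of the edges and read off its value on the third. This shows that the ratios of the numbers $|z_j-z_k|^2|z_j+z_k|$ are rational powers of $u$. Equivalently, this holds for the ratios of
\[|w_j-w_k|\,|w_i-1|^2.\]

Let $v$ be a finite valuation of $\tilde K$ with $v(u)=0$, and put $\beta_i=v(w_i-1)$. Then $v(w_j-w_k)+2\beta_i$ does not depend on $i$. Since $w_1w_2w_3=1$, the smallest $\beta_i$ occurs twice. If $\beta_1=\beta_2<\beta_3$, the value is $3\beta_1$ for $i=1$ and larger for $i=3$. So the $\beta_i$ are equal, and so are the $v(w_j-w_k)$.

We now use the product formula. Let $V=\pm u^a$ and $V'=\pm u^{a'}$ be different from $1$, with $|a|>|a'|$ and $v(V-1)=v(V'-1)$ whenever $v(u)=0$. Then $V>0>V'$ in some real embedding. For otherwise $|V+V^{-1}-2|\ge|V'+V'^{-1}-2|$ at every place of the totally real field $\tilde K$, with strict inequality at one of them.

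Number the edges so that $a_1,a_2$ are odd, $a_3$ is even and $|a_1|\le|a_2|$. Then $w_3$ and $w_1/w_2$ are both totally positive or both totally negative. In the first case we get $|a_1|=|a_2|$, so $w_1=w_2$ or $w_3=1$, which is false. In the second case take $(V,V')=(w_3,w_1)$ if $a_1a_2>0$, and $(V,V')=(w_1/w_2,w_1/w_3)$ if $a_1a_2<0$. Both choices give a contradiction.
\end{proof}

\subsection{Irreducible cusps}

\begin{prop}\label{prop:31}
The Kenyon-Smillie curve is the only algebraically primitive Teichm\"uller curve in $\St(3,1)$.
\end{prop}

\begin{proof}
A saddle connection $\delta$ from $Q$ to $P$ gives an irreducible cusp. Put $P=\infty$ and $Q=0$. By Lemma~\ref{lem:comp}(a) the branches are $z_l^\pm=\rho_le^{\pm i\theta_l}$ with $\theta_l\in\pi\QQ$. By \eqref{eq:dual} we can take all $\rho_l$ real.

\emph{The torsion order.} Complex conjugation fixes the zeros and exchanges the two ends of each cylinder. So each cylinder is crossed by a closed saddle connection. These three curves and the core curves form a basis of $H_1(X,\ZZ)$. A closed saddle connection is an integral combination of the core curves parallel to it, since all components of stable curves are rational. So the core curves of all directions generate $H_1(X,\ZZ)$.

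In any direction, Lemma~\ref{lem:height} shows that the crossing numbers of $[\delta]$ agree modulo $\ZZ$ with the currents of $\eta_{PQ}$, up to sign. By Lemma~\ref{lem:31} these are $0$ or $\pm\frac13$. Hence $3[\delta]$ is integral, and $z_i^+/z_i^-$ is a cube root of unity. So we may write $z_i^\pm=\rho_i\zeta^{\pm1}$ with $\rho_i$ real and $\zeta$ a fixed primitive cube root of unity.

\emph{The stable curve.} The zeros of $\omega$ give $\sum c_i\rho_i^r=0$ for $r=-1,1,2$. With $w_i=1/\rho_i$ this forces $\sum w_i=0$. Scale so that the $w_i$ are the roots of $w^3-3w-\kappa$. By \eqref{eq:dual}, Corollary~\ref{cor:H}(b) applies with all $b_i=1$. Here
\[\Omega_{jk}=\log\frac{|z_j^+-z_k^+|^2}{|z_j^+-z_k^-|^2}=\log\frac{(w_j-w_k)^2}{w_j^2+w_jw_k+w_k^2}=\log\frac{(w_j-w_k)^2}3 .\]
So the discriminant $108-27\kappa^2$ equals $27$, and $\kappa=\pm\sqrt3$. The sign is changed by $z\mapsto-z$. Thus $(X_0,\omega)$ is unique up to scale.

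\emph{The plumbing coefficients.} Write $\prod(\rho-\rho_i)=p(\rho)=\rho^3-a\rho^2+b$. Then $c_i\rho_i\propto1/p'(\rho_i)$, and $x$ is an affine function of $z^2+az+b/z$. Put $t_i=T_i^*/\rho_i^2$. Proposition~\ref{prop:first}(a) and (b), with $f=x$, give
\[\sum_i\frac{t_i}{\rho_i}=0,\qquad \sum_i t_i\,\frac{3\rho_i^2-a\rho_i}{p'(\rho_i)}=0 .\]
The vector $(1,1,1)$ solves the first equation but not the second. So the solution is unique up to scale. The Galois group over $\QQ(\sqrt3)$ permutes the $\rho_i$ transitively, so no coordinate of the solution vanishes. Hence all edges are minimal and the ratios of the $T_i$ are determined. So $C$ is unique, and the Kenyon-Smillie curve is an example.
\end{proof}

\section{The other strata with several zeros}\label{sec:several}

\subsection{The principal stratum}

\begin{prop}\label{prop:1111}
There is no algebraically primitive Teichm\"uller curve in $\St(1,1,1,1)$.
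\end{prop}

\begin{proof}
Consider a cusp with a component $Z$ that contains at least two zeros. Any saddle connection between different zeros gives one. By Lemma~\ref{lem:comp}(b), $Z$ cannot contain exactly three zeros, since it would have five branches. This leaves four cases. On components with two zeros we use the coordinate $z$ of Lemma~\ref{lem:comp}(c), and we take derivatives and plumbing coefficients with respect to $\log z$.

\smallskip
\emph{Case 1: $X_0$ is irreducible.} The forms of the loops are $dz/p_i$, where the $p_i$ are quadratic polynomials of discriminant $1$. Then $\omega=F\,dz/(p_1p_2p_3)$ with $F=\sum c_ip_jp_k$. The $\eta_{PQ}$ span the forms $\phi\,dz/F$ with $\deg\phi\le2$. If $f$ has values $f_i$ at the nodes, then
\[f-f_i=p_i\psi_i/F,\qquad \psi_i=c_j(f_j-f_i)p_k+c_k(f_k-f_i)p_j .\]
Let $(\,,)$ be the bilinear form of the discriminant, and put $g_{ij}=(p_i,p_j)$. The term of the $i$-th node in Proposition~\ref{prop:first}(a) is a fixed nonzero multiple of
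\[T_i\bigl(\phi(z_i^+)\psi_i(z_i^-)+\phi(z_i^-)\psi_i(z_i^+)\bigr).\]
The bracket is a fixed nonzero multiple of $(\phi,\psi_i-(\psi_i,p_i)p_i)$, as one sees by moving $z_i^\pm$ to $0,\infty$. Since $\phi$ and the $f_i$ are arbitrary, the three polynomials
\[v_k=\bigl(t_i(p_k-g_{ik}p_i)-t_j(p_k-g_{jk}p_j)\bigr)/c_k\]
are equal. Here $t_i$ is a nonzero multiple of $T_i^*$.

Suppose that the $p_i$ are linearly independent. The coefficients of $p_i$ give
\[-t_ig_{ik}/c_k=t_ig_{ij}/c_j=(t_j-t_k)/c_i .\]
If no $t_i$ vanishes, any two of the numbers $c_ig_{jk}$ have sum zero, so all $g_{jk}$ vanish. Then the pairs of branches are harmonic. This is impossible, since two pairs of mirror images have positive cross-ratio. If $t_3=0$, say, then $t_1=t_2\ne0$ and $g_{12}=c_2/c_1=c_1/c_2$, against independence.

If the $p_i$ are dependent, we can assume that $p_i$ is a multiple of $w-w_i$, where $w=z^2$. Then $F$ is a quadratic polynomial in $w$ with distinct roots. For $\phi\in\{1,w\}$ the relation reads $\sum t_i\,\phi(w_i)\frac{df}{dw}(w_i)=0$, after rescaling the $t_i$. The functions $F^2\phi\,df/dw$ span all cubic polynomials in $w$. So all $t_i$ vanish, which is absurd.

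\smallskip
\emph{Case 2: three components.} We use the notation of Lemma~\ref{lem:comp}(d), with a coordinate $\xi$ on each $L_i$ that has the zero at $\infty$. Every $f$ is affine on $L_i$. Let $\gamma_{12},\gamma_{34}$ be the cycles through the indicated edges. For these cycles and $\eta=dz/z$ on $Z$, Proposition~\ref{prop:first}(a) gives
\[c_1T_1^*+c_2T_2^*=0,\qquad c_3T_3^*+c_4T_4^*=0.\]

The edge $5$ is not the only minimal one. To see this, take $\gamma_{34}$ and $\eta_{PS}$ with $P\in Z$ and $S\in L_2$. The relation would force the affine function $g|_{L_1}$ to be constant. But its values at the nodes are nonzero rational multiples of $1/c_e$.

So we may assume that $m_1=m_2$ and $|T_1/T_2|=|c_2/c_1|$. On $L_1$ we have $|\xi_5-\xi_1|/|\xi_5-\xi_2|=|c_2/c_1|$. The flow condition for $H(\gamma_{12})$ at $L_1$ becomes
\[0=n_1\log|T_1/T_2|+n_5\log|c_2/c_1|=(n_1+n_5)\log|c_2/c_1|.\]
This contradicts independence.

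\smallskip
\emph{Case 3: two components $Z,Z'$ with loops $1$ and $3$, joined by edges $2$ and $2'$.} The branches on $Z$ are $e^{\pm i\theta_1}$ and $e^{\pm i\theta_2}$, with $\theta_l\in\pi\QQ$ and $c_1\sin\theta_1=-c_2\sin\theta_2$. Every $f$ is affine in $z+1/z$, and likewise on $Z'$.

Take $\eta=dz/z$ on $Z$. The loop $3$ gives $T_2^*+T_{2'}^*=0$, and the loop $1$ gives $T_1^*=0$. By symmetry $T_3^*=0$. So exactly the edges $2,2'$ are minimal, and $T_2=-T_{2'}$.

Now take $\eta=\dlog(z+1/z-2\cos\theta_2)$ on $Z$, and minus the analogous form on $Z'$. This is allowed since $m_2=m_{2'}$. On $Z$ we have $g\propto\sin\theta\,(\cos\theta-\cos\theta_1)$, where $z=e^{i\theta}$. The relation for the loop $3$ says that $g'(\theta_2)=0$, that is,
\[\cos2\theta_2=\cos\theta_1\cos\theta_2 .\]
So $|\cos2\theta_2|<|\cos\theta_2|$, and hence $2\cos2\theta_2>-1$. The same holds for all conjugates. By Lemma~\ref{lem:roots}, $\cos^2\theta_2$ lies in $\QQ(\sqrt5)$. Then so do $\cos^2\theta_1$ and $(c_1/c_2)^2$, a contradiction.

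\smallskip
\emph{Case 4: two components $Z,Z'$ joined by four edges.} Let $z_e$ and $z_e'$ be the branches. The values of the functions $f$ at the nodes form the space
\[c^\perp=\operatorname{span}(1,z,1/z)=\operatorname{span}(1,z',1/z').\]
Taking $\eta=dz/z$ and $\eta=dz'/z'$ shows that $(c_eT_e^*)$ annihilates $z'^{\pm1}$ and $z^{\pm1}$.

Suppose that these four vectors span $c^\perp$. Then all $T_e^*$ are equal. Up to a factor and an added scalar, $H$ is then given by the matrix with zero diagonal and entries
\[M_{ef}=\log\bigl(|z_e-z_f||z'_e-z'_f|\bigr).\]
It preserves flows, so its row sums are equal. This means $M_{12}=M_{34}$, $M_{13}=M_{24}$ and $M_{14}=M_{23}$. Then $(1,1,-1,-1)$ is an eigenvector. By Corollary~\ref{cor:H}(a) with $\ell=0$, $H$ is a scalar, so all $M_{ef}$ are equal. But the two inscribed quadrilaterals have the same diagonal pairs, since the residues alternate. By Ptolemy's theorem the product of the diagonals exceeds the product of two opposite sides in both. This is a contradiction.

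So $z'_e=Az_e+B/z_e$ for some $A,B$. If $AB\neq0$, the condition $|z'_e|=1$ leaves two values for $z_e^2$. The branches then form two antipodal pairs with equal residues, against independence. So $AB=0$, and $X$ has a hyperelliptic involution $\iota$ that exchanges $Z$ and $Z'$ and preserves each cylinder.

We have shown that, whenever a component contains two zeros, $\iota$ exists and moves that component. But a saddle connection crossing one of our cylinders joins a zero $P$ to $\iota(P)$. In its direction $\iota$ preserves the component of $P$. This is a contradiction.
\end{proof}

\subsection{One double zero and two simple zeros}

\begin{prop}\label{prop:211}
There is no algebraically primitive Teichm\"uller curve in $\St(2,1,1)$.
\end{prop}

\begin{proof}
Let $\operatorname{div}\omega=2P+Q+R$.

\emph{Step 1: if $P$ and a simple zero lie on one component, the cusp is irreducible.} Otherwise $Z$ contains $P=\infty$ and $Q=0$, say. It has a loop with branches $\rho e^{\pm i\theta}$, and three branches $z_e$ on the unit circle leading to the component $L$ of $R$. The function $z+\rho^2/z$ on $Z$ extends to some $f=\alpha_\gamma/\omega$, which is an affine coordinate on $L$. The residues on $L$ are real, so the three values $z_e+\rho^2/z_e$ are collinear. They lie on an ellipse, which must degenerate. So $|\rho|=1$. Now all poles on $Z$ lie on the unit circle, and $z\mapsto1/\bar z$ shows that $P$ and $Q$ have the same order. This is false.

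\emph{Step 2: choice of a cusp.} A saddle connection from $P$ to a simple zero gives an irreducible cusp. By Lemma~\ref{lem:comp}(b) we can take the zeros real and each pair of branches complex conjugate. The real line consists of three saddle connections. Two more lie in the upper half plane. They are either $PQ$ and $PR$, or $QR$ and a loop at $P$. In particular, no closed saddle connection at $Q$ is horizontal at an irreducible cusp.

These two arcs cut the half plane into three faces. The middle face is one end of a cylinder whose other end is its mirror image. Take a direction that joins each boundary point of this cylinder to its mirror image. In this direction there are closed saddle connections of equal length at $P$, $Q$ and $R$. Each real segment on the middle face sweeps out a cylinder with this circumference.

By Step 1 and Lemma~\ref{lem:comp}(c), the new cusp has three components. We use the notation of Lemma~\ref{lem:comp}(d), with $P\in Z$. No two edges have the same circumference, so the middle face has only one real segment, namely $QR$. Thus $|c_5|$ is the circumference corresponding to a closed saddle connection at $P$.

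By \eqref{eq:HN}, $x$ is a coordinate on each component, with the zero at $\infty$. Let $z_1,\dots,z_5\in\tilde K$ be its values at the nodes. The three saddle connections on $Z$ cross the three intervals between its real poles. Their lengths are given by the partial sums of the residues. By independence, one of them separates the edges $1,2$ from $3,4$. So we may assume that $z_1<z_2<z_3<z_4$. Put
\[\ell_1=(x-z_1)(x-z_2),\qquad \ell_2=(x-z_3)(x-z_4),\qquad \Lambda=\ell_2-\ell_1 .\]
Matching residues shows that $\Lambda(z_5)=0$ and that, up to a common factor,
\[\omega|_Z=\frac{dx}{\ell_1\ell_2},\qquad \omega|_{L_1}=-\frac{dx}{\ell_1\Lambda},\qquad \omega|_{L_2}=\frac{dx}{\ell_2\Lambda}.\]

\emph{Step 3: all moduli are equal.} Put $B_e=\log|(z_e-z_3)/(z_e-z_4)|$. Then $B_1,B_2\neq0$ and $B_5=B_1+B_2$. The flow condition for $H(\gamma_{34})$ at $L_1$ reads
\[(n_1-n_5)B_1+(n_2-n_5)B_2=0 .\]
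Suppose that $n_1,n_2,n_5$ are not all equal. Then $B_2\in\QQ B_1$, and Corollary~\ref{cor:H}(a) applies with $\ell=B_1$. Evaluating $H(\gamma_{12})$ on the edge $3$ gives $\log|(z_3-z_1)/(z_3-z_2)|\in\QQ B_1$.

So the ratios of $z_3-z_2$, $z_3-z_1$, $z_4-z_2$, $z_4-z_1$ generate a cyclic group, with a generator $u>1$ in $\tilde K$. The linear relation among these four numbers gives
\[u^p-u^r-u^s+1=0,\qquad p>r,s>0,\qquad \gcd(p,r,s)=1 .\]
Since $\QQ(u)\supset K$, this polynomial has at least three real roots other than $\pm1$. By Descartes' rule, at most one of them is positive, and at most one is negative if $r\equiv s\bmod2$. If $r\not\equiv s$, none is negative, because $|v^r-v^s|<|v^p-1|$ for positive $v\ne1$. This is a contradiction. The same argument applies to $L_2$.

\emph{Step 4: the plumbing coefficients.} Put $\phi=\ell_1\Lambda$ and
\[t_e=T_e\,(\ell_1'^2\ell_2)(z_e)\ \ (e=1,2),\quad t_e=T_e\,(\ell_2'^2\ell_1)(z_e)\ \ (e=3,4),\quad t_5=-T_5\Lambda'^2\ell_1(z_5).\]
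For a flow with values $\gamma_1,\gamma_2,\gamma_5$ at the branches $a$ of $L_1$ we have
\[\sum k_a=\sum\gamma_e\log|\phi'(z_e)|,\qquad \sum k_{a'}=-(\gamma_1+\gamma_2)\log|z_1-z_2|-\gamma_5\log|\Lambda'|.\]
So the flow condition at $L_1$ is $\sum\gamma_e\log|t_e|=0$. Hence $|t_1|=|t_2|=|t_5|$.

Apply Proposition~\ref{prop:first}(a) with the following data on $Z,L_1,L_2$:
\[f=(\ell_1,\,0,\,-\Lambda),\qquad \eta=(-\dlog\ell_1,\ \dlog\phi,\ -\dlog\Lambda).\]
Then $g=(-\ell_1'\ell_2,-\phi',-\Lambda'\ell_2)$. The terms of the edges $3,4$ vanish, and we get
\[\sum_{e=1,2,5}t_e\,\frac{\phi''(z_e)}{\phi'(z_e)^3}=0 .\]
The three coefficients are real, and they are nonzero by independence. They sum to zero by the residue theorem for $dx/\phi^2$. So $t_1,t_2,t_5$ are either equal, or distinct and collinear. They lie on a circle, so they are equal. By symmetry all five $t_e$ are equal.

Finally, Proposition~\ref{prop:first}(b) gives $\sum_{e\le4}c_eT_e=0$, with residues taken on $Z$. Translate so that $z_{1,2}=\mp a$ and $z_{3,4}=d\mp b$. The relation becomes $(c_2-c_1)/a=(c_4-c_3)/b$, that is,
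\[(b^2-a^2)(d^2-a^2-b^2)=0 .\]
Since $d>a+b$, we get $a=b$. Then $c_1=-c_4$, against independence.
\end{proof}

\subsection{Two double zeros}
Let $\operatorname{div}\omega=2P+2Q$, in the odd component. Then no hyperelliptic involution exchanges $P$ and $Q$.

\begin{lem}\label{lem:22}
At a reducible cusp the two components are joined by four edges, and at least two of them are minimal.
\end{lem}

\begin{proof}
The other possible graph has loops $\gamma_1,\gamma_3$ and a cycle $\gamma_2$ of length two. Write $c=\sum c_i\gamma_i$. On the first component put $P=\infty$. After a translation its branches are $\pm y_1,\pm y_2$ with $c_1y_1+c_2y_2=0$. The second component is similar. Hence
\[\Omega_{12}=2\log\Bigl|\frac{c_1+c_2}{c_1-c_2}\Bigr|,\qquad \Omega_{23}=2\log\Bigl|\frac{c_3+c_2}{c_3-c_2}\Bigr|,\qquad\Omega_{13}=0 .\]
Since $\langle c^{(2)},c^{(3)}\rangle=0$, Corollary~\ref{cor:H}(b) applies with $b_i=N_{K/\QQ}(s_i)/\langle\gamma_i,\gamma_i\rangle\ne0$. So $b_3\Omega_{12}+b_1\Omega_{23}=0$. This is a multiplicative relation in $K$, so it holds in all three embeddings. The signs of $\Omega_{12}$ and $\Omega_{23}$ are those of $c_1c_2$ and $c_2c_3$. Hence all conjugates of $c_1c_3$ have the same sign. But orthogonality gives $\sum_jc_1^{(j)}c_3^{(j)}/\langle c^{(j)},c^{(j)}\rangle=0$, a contradiction.

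So there are four edges. Let $z_e,z_e'$ be their branches, with $P$ and $Q$ at infinity. Since the component is odd, $z_e'$ is not an affine function of $z_e$. The canonical map therefore sends the two components to different conics through four common points. By B\'ezout's theorem they meet transversally.

Suppose that $e$ is the only minimal edge. By transversality, Proposition~\ref{prop:first}(a) forces $g=\eta_{PQ}/\omega$ to have derivative zero at both branches of $e$. This gives the first of the equations
\[\sum_{f\ne e}\frac{n_e+n_f}{z_e-z_f}=0,\qquad \sum_{f\ne e}\frac{c_e+c_f}{z_e-z_f}=0 .\]
The second is the same computation for $\omega/\omega$. By independence they determine the $z_f$ up to an affine map. They also hold for the $z'_f$, a contradiction.
\end{proof}

\begin{prop}\label{prop:22}
There is no algebraically primitive Teichm\"uller curve in $\St(2,2)^{\mathrm{odd}}$.
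\end{prop}

\begin{proof}
Pass to a finite cover of $C$ whose completion carries a stable family with sections $P,Q$. Let $\psi_P,\psi_Q$ be their cotangent lines. These have positive degree, since their cubes are isomorphic to the bundle spanned by $\omega$. At a reducible cusp put $r=1/\sum n_e$. By Lemma~\ref{lem:22}, $\min m_e>2r$.

On the smooth fibers let $F$ have divisor $N(P-Q)$. The quotient of its leading coefficients at $P$ and $Q$ is a nowhere vanishing section of $(\psi_P\otimes\psi_Q)^N$. Since $\dlog F$ has imaginary periods, it tends to $N\eta_{PQ}$ at a cusp. So the section has order $Nr$ at a reducible cusp and order $0$ at an irreducible one. Thus
\begin{equation}\label{eq:count}
\deg(\psi_P\otimes\psi_Q)=\sum_{\text{reducible cusps}}r .
\end{equation}

On every fiber, only the multiples of $\omega$ vanish at both $P$ and $Q$. Otherwise a nonconstant $\alpha/\omega$ would have at most simple poles there, and would give a hyperelliptic involution exchanging them. So there is a function $f_P=\alpha/\omega$ with a double pole at $P$ and at most a simple pole at $Q$. It is unique up to affine maps. Define $f_Q$ symmetrically. Dividing
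\[\Res_P(f_P\,df_Q)\]
by the leading coefficients of $f_P$ at $P$ and of $f_Q$ at $Q$ gives a holomorphic section $S$ of $(\psi_P\otimes\psi_Q)^2$.

At a reducible cusp, $f_P$ and $f_Q$ are polynomials on the component of $P$, so $S$ vanishes. Plumbing changes these functions by $O(q^{\min m_e})$. So $S$ vanishes to order greater than $2r$. By \eqref{eq:count}, $S$ is identically zero.

Now take an irreducible cusp, with $P=\infty$ and $Q=0$. Write
\[f_P=z^2+Az+B/z,\qquad f_Q=z^{-2}+A'/z+B'z .\]
Then $S=0$ means $2+AA'-BB'=0$. Put $\sigma_i=z_i^++z_i^-$ and $w_i=z_i^+z_i^-$. Both functions take equal values at $z_i^\pm$, so
\[\sigma_i=B/w_i-A=B'w_i^2-A'w_i .\]
Hence the $w_i$ are distinct, and they are the roots of the nonzero polynomial $B'w^3-A'w^2+Aw-B$. Put $\kappa=BB'$, $p=\prod(w_j+w_k)/\prod w_i$ and
\[\Gamma_i=\frac{\sigma_i^2}{w_i}=\kappa\,\frac{(w_j+w_k)^2}{w_jw_k}.\]
We have $AA'=\kappa(p+1)$, so $\kappa p=-2$. Therefore
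\[\prod\Gamma_i=\kappa^3p^2=4\kappa,\qquad \sum\Gamma_i=\kappa(p+4)=4\kappa-2.\]
Also $\Gamma_i=2+\zeta_i+\zeta_i^{-1}$ for the root of unity $\zeta_i=z_i^+/z_i^-\neq1$. Eliminating $\kappa$ gives
\[\sum_{i=1}^3\frac1{3+\zeta_i+\zeta_i^{-1}}=1 .\]

Each term exceeds $\frac15$, so each is less than $\frac35$, and the same holds for all conjugates. By Lemma~\ref{lem:roots} the order of $\zeta_i$ is $3,4,6,10$ or $14$. The average of the corresponding term over its conjugates is $\frac12,\frac13,\frac14,\frac7{22}$ or $\frac{31}{87}$. Three such averages sum to $1$, so the prime $29$ excludes the order $14$. Hence the $\Gamma_i$ and $\kappa$ lie in $\QQ(\sqrt5)$.

Finally, the zeros of $\omega$ give $c_i(z_i^+-z_i^-)\propto w_i(w_j-w_k)$. So
\[c_i^2\propto\frac{\Gamma_i-4\kappa}{\Gamma_i-4},\]
and $(c_1/c_2)^2\in\QQ(\sqrt5)$. This is a contradiction.
\end{proof}

\section{The minimal stratum}\label{sec:min}

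Here every cusp is irreducible. Put $P=\infty$ and $z_i^\pm=a_i\pm b_i$. By \eqref{eq:dual} we can take $b_i$ real and proportional to $m_ic_i^{(3)}$. Put $W_i=c_ib_i$, and let $x_i$ be the value of $x$ at the $i$-th node. The zero of order four and \eqref{eq:HN} give
\begin{equation}\label{eq:four}
\begin{gathered}
\sum W_i=\sum W_ia_i=\sum W_i(3a_i^2+b_i^2)=\sum W_ia_i(a_i^2+b_i^2)=0,\\
W_i\propto x_j-x_k .
\end{gathered}
\end{equation}

\subsection{The hyperelliptic component}

\begin{prop}\label{prop:4hyp}
The double regular heptagon generates the only algebraically primitive Teichm\"uller curve in $\St(4)^{\mathrm{hyp}}$.
\end{prop}

\begin{proof}
We may assume that $a_i=0$, and we replace $x$ by the affinely equivalent function $z^2$. Let $O$ be the orthogonal matrix whose $l$-th column is the unit vector in the direction $(\sqrt{m_i}\,c_i^{(l)})_i$. It has no zero entry. Scale $z$ so that $x_i=b_i^2=m_iO_{i3}^2$. Then $W_i\propto O_{i1}O_{i3}$.

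Since $c_i\propto(b_j^2-b_k^2)/b_i$, the field $K$ is contained in its third conjugate. So $K$ is Galois, and its automorphisms permute the columns of $(O_{il}^2)$ cyclically.

By interpolation at the nodes, $\omega_3/\omega_1$ is a multiple of the monic polynomial
\[y(x)=\sum_iO_{i3}^2(x-x_j)(x-x_k).\]
Proposition~\ref{prop:first}(b) and (c) give
\begin{equation}\label{eq:hyp}
\sum W_iT_i^*=0,\qquad \sum W_i^2y'(x_i)T_i^*=0 .
\end{equation}
These equations are independent, because the numbers $W_iy'(x_i)$ sum to zero and do not all vanish. The first one shows that at least two edges are minimal.

\emph{All moduli are equal.} Otherwise rescale them to $(1,1,\mu)$ with $\mu>1$. Put
\[P_l=O_{3l}^2,\qquad \lambda=2\mu+1,\qquad A=3\lambda-1,\qquad B=\lambda(\lambda+1).\]
Let $\sigma=x_1+x_2=1-P_3$ and $p=x_1x_2$, and note that $x_3=\mu P_3$. By \eqref{eq:hyp} we have $W_1y'(x_1)=W_2y'(x_2)$, which simplifies to
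\[4p\,(1+\lambda P_3)=\sigma P_3(A-BP_3).\]
It follows that
\[\sigma^2-4p=\frac{\sigma(1-\lambda P_3)^2}{1+\lambda P_3},\qquad \sigma^2-2p-\sigma x_3=\frac{\sigma(1-\lambda P_3)}{1+\lambda P_3}.\]
We have $O_{i1}\propto(x_j-x_k)/O_{i3}$, and the second column is the cross product of the other two up to sign. So
\[\frac{P_2}{P_1}=\frac{P_3(\sigma^2-2p-\sigma x_3)^2}{p\,(\sigma^2-4p)}=\frac4{A-BP_3}.\]
By Galois conjugation, $P_j(A-BP_k)=4P_i$ for all cyclic $(i,j,k)$.

Let $e_1=1,e_2,e_3$ be the elementary symmetric functions of the $P_l$. We add the three equations, add them with weights $P_i$, and multiply them. This gives
\[A-Be_2=4,\qquad Ae_2-3Be_3=4-8e_2,\qquad A^3-A^2B+AB^2e_2-B^3e_3=64 .\]
Eliminating $e_2$ and $e_3$ yields
\[(B-3A+12)(4B-A^2-4A-16)=0.\]
The second factor is $-5\lambda^2-2\lambda-13\neq0$. So $e_2=\frac13$, which forces all $P_l=\frac13$. Then $x_3$, $\sigma$ and $p$ are rational. So $(c_1/c_2)^2$ has degree at most two, a contradiction.

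\emph{The stable curve.} Put $Q_{rsuv}=\sum_iO_{ir}O_{is}O_{iu}O_{iv}$. The relation $\sum W_ib_i^2=0$ and its conjugates say that $Q_{1333}=Q_{2111}=Q_{3222}=0$. Put $\alpha_i=Q_{ijjj}$ and $d_i=Q_{iijj}$. The matrices
\[M_{rs}=(Q_{rsuv})_{u,v}=O^{\mathsf T}\operatorname{diag}(O_{ir}O_{is})\,O\]
satisfy $\sum M_{rr}=I$ and $M_{11}M_{22}=M_{12}^2$. The first identity gives $Q_{ijkk}=-\alpha_i$ and
\[M_{11}=\begin{pmatrix}1-d_1-d_3&0&\alpha_3\\0&d_1&-\alpha_2\\ \alpha_3&-\alpha_2&d_3\end{pmatrix}.\]
The eigenvalues $O_{i1}^2$ of this matrix are distinct, and its eigenvectors have no zero entry. So $\alpha_3\neq0$, and likewise $\alpha_1,\alpha_2\ne0$. The entries $(1,1)$ and $(1,2)$ of the second identity read
\[d_1(1-2d_1-d_3)=\alpha_2^2+\alpha_3^2,\qquad \alpha_1(1-2d_1-d_3)=\alpha_2\alpha_3 ,\]
and the cyclic permutations hold as well. So $d_i=\alpha_i(\alpha_j^2+\alpha_k^2)/(\alpha_j\alpha_k)$. Substituting back gives
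\[\alpha_1\alpha_2\alpha_3=2(\alpha_1^2\alpha_2^2+\alpha_2^2\alpha_3^2+\alpha_3^2\alpha_1^2)+\alpha_i^2\alpha_k^2\qquad\text{for all }i.\]
Hence $\alpha_i^2=\frac1{49}$ and $d_i=\frac27$. The characteristic polynomial of $7M_{11}$ is $t^3-7t^2+14t-7$, and the same holds for $7M_{33}$. This determines the $b_i^2$, and so $(X_0,\omega)$.

By \eqref{eq:hyp} the ratios of the $T_i$ are determined too. So $C$ is unique, and the heptagon is an example.
\end{proof}

\subsection{The odd component}
A cylinder is \emph{simple} if each of its boundaries is a single saddle connection. We need three cylinder diagrams.

In diagram A the cylinders $1$ and $3$ are simple. The top and the bottom of the cylinder $2$ each consist of a boundary of $1$, a boundary of $3$ and one common saddle connection, in the same cyclic order.

In diagrams B and C there are saddle connections $\ell_1,\dots,\ell_5$, and the six boundaries are
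\[v_1=\ell_1,\qquad v_r=\ell_{r-1}\cup\ell_r\quad(2\le r\le5),\qquad v_6=\ell_5.\]
They are paired into cylinders as $(16)(23)(45)$ in B, and as $(14)(25)(36)$ in C.

\begin{lem}\label{lem:odd}
At a cusp in $\St(4)^{\mathrm{odd}}$, put $t=(x_1-x_2)/(x_2-x_3)$.
\begin{enumerate}[(a)]
\item We have
\[\varphi(t):=\frac{t^3(t+2)}{2t+1}=\frac{c_1^{-2}-c_2^{-2}}{c_3^{-2}-c_2^{-2}} .\]
\item Two edges are minimal. The third is minimal or has at least twice their modulus.
\item The diagram is A, B or C. In diagram A we have $t>0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:HN}, $x$ is a polynomial of degree at most three with $x(z_i^+)=x(z_i^-)$. In degree two the $a_i$ would be equal and $X$ would be hyperelliptic. So after a translation $x$ is an affine function of $z^3-pz$, and $3a_i^2+b_i^2=p$. In particular the $a_i$ are distinct. Now \eqref{eq:four} gives $W_i\propto a_j-a_k$ and $\sum a_i=0$. Thus $a_i=\kappa(W_j-W_k)$ for some $\kappa\ne0$.

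Since $(W_j-W_k)^2=2\sum W_l^2-3W_i^2$, the number $W_i^2(c_i^{-2}-9\kappa^2)$ does not depend on $i$. The $c_i^2$ are distinct. So this number is nonzero, the $W_i^2$ are distinct, and $\kappa^2$ is real. Moreover $c_i^{-2}$ is an affine function of $W_i^{-2}$. As $W\propto(1,-1-t,t)$, this is (a).

In Proposition~\ref{prop:first}(b) the term of the $i$-th node is proportional to $W_ia_iT_i\neq0$. So no value below $2\min m_e$ is taken by exactly one $m_e$. This is (b).

If $\kappa^2>0$, the six poles are real. The five saddle connections cross the five intervals between them, which gives the boundaries $v_1,\dots,v_6$. A cylinder pairs an odd with an even boundary of the same length. Besides B and C this allows only $(16)(25)(34)$, which is hyperelliptic.

If $\kappa^2<0$, the reflection in the imaginary axis exchanges the ends of each cylinder. The axis is a saddle connection, and two more lie on each side of it. If these are nested, we get the hyperelliptic diagram again. Otherwise we get A. Take all $b_i>0$. Adjacent faces have residues of opposite sign, so $W_1$ and $W_3$ have the same sign. Thus $t=W_3/W_1>0$.
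\end{proof}

\begin{lem}\label{lem:A}
Some direction has diagram A.
\end{lem}

\begin{proof}
In diagram B, the saddle connection $\ell_2$ lies on both boundaries of one cylinder. So it crosses a simple cylinder of another direction. Its two ends make an angle $3\pi$ at $P$. A saddle connection crossing the simple cylinder of diagram B has ends at angle $5\pi$, and diagram C has no simple cylinder. So the new direction has diagram A. It remains to find a simple cylinder on a surface with diagram C.

Suppose there is none. Number the cylinders $(14)$, $(25)$, $(36)$ by $1,2,3$, with heights $h_i$. Writing $\ell_r$ also for lengths, the circumferences are
\[c_1=\ell_1=\ell_3+\ell_4,\qquad c_2=\ell_2+\ell_3+\ell_4,\qquad c_3=\ell_5=\ell_2+\ell_3.\]
Develop the surface from $\ell_4$ across the cylinder $2$ to a lift of $\ell_1$, and then across the cylinder $1$ to a lift of $\ell_4$. The parallelogram between the two copies of $\ell_4$ meets the line of $\ell_1=[0,c_1]$ in an interval $[o,o+\ell_4]$. If $-\ell_4<o<c_1$, its leaves through $\ell_1$ form a cylinder. This cylinder is simple unless $o=0$ or $o=\ell_3$.

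Changing the two lifts changes $o$ by arbitrary multiples of
\[\delta=\frac{c_1h_2}{h_1+h_2}<c_1\qquad\text{and}\qquad \frac{m_1}{m_2}\,\delta .\]
So some value of $o$ lies in $(-\ell_4,c_1)$, and all such values are $0$ or $\ell_3$. This forces $\delta=\ell_3\ge\ell_4$ and $m_1/m_2\in\ZZ$. By symmetry $\ell_3\geq\ell_2$, so $c_1/c_2>\frac12$. The equation $\delta=\ell_3$ says that
\[\frac{m_1c_1}{m_2c_2}=\frac{\ell_4}{\ell_3}\le1.\]
Hence $m_1=m_2$ and $\ell_4(c_2-\ell_3)=\ell_3^2$. By symmetry $\ell_2(c_2-\ell_3)=\ell_3^2$. So $c_1=c_3$, against independence.
\end{proof}

\begin{prop}\label{prop:4odd}
There is no algebraically primitive Teichm\"uller curve in $\St(4)^{\mathrm{odd}}$.
\end{prop}

\begin{proof}
Take a direction with diagram A. Normalize the circumferences so that $c_2=1$ and $c_1>c_3>0$, and the heights so that $h_i=m_ic_i$. Put $e=1-c_1-c_3>0$. The function $\varphi$ is increasing for $t>0$, so Lemma~\ref{lem:odd} gives $0<t<1$.

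\emph{The vertical direction.} Shear so that the cylinder $2$ splits into three rectangles. One closes up to a vertical cylinder of width $e$ and circumference $h_2$. For $i=1,3$, the cylinder $i$ and its adjacent rectangle form a slit torus. There the vertical return map is a rotation of some finite order $p_i$. So this torus is one vertical cylinder, of width $c_i/p_i$ and circumference $w_ih_2$, where
\[w_i=\frac{p_i}{1-\varepsilon_i},\qquad \varepsilon_i=\frac{h_i}{h_i+h_2}.\]

The vertical moduli are commensurable, so $\varepsilon_1,\varepsilon_3,e$ are rational multiples of each other. Put $k=\varepsilon_1/\varepsilon_3$ and $s=kt$. The second embedding multiplies these three numbers by a common factor $\lambda$. So $x_2=1$ and $x_i-1=(\lambda-1)/(1-\lambda\varepsilon_i)$ for $i=1,3$, and in particular $\lambda\ne1$. Conjugating $e=1-c_1-c_3$ gives
\[e=-\frac{c_1}{1-\lambda\varepsilon_1}-\frac{c_3}{1-\lambda\varepsilon_3},\qquad\text{while}\qquad t=-\frac{1-\lambda\varepsilon_3}{1-\lambda\varepsilon_1}.\]
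Eliminating $\lambda$ yields
\begin{equation}\label{eq:chord}
\frac{s-t}{1+s}=\frac{c_1t-c_3}{e}.
\end{equation}
At the vertical cusp the values of $x$ are $1$ and $1+\varepsilon_i(x_i-1)$. So Lemma~\ref{lem:odd}(a) gives
\begin{equation}\label{eq:vert}
\varphi(s)=\frac{1-w_1^{-2}}{1-w_3^{-2}}.
\end{equation}

\emph{Bounds for $s$.} Fix $t$ and consider the curve $\xi_1^{-2}-1=\varphi(t)(\xi_3^{-2}-1)$ in the unit square. Its slope is $d\xi_3/d\xi_1=(\xi_3/\xi_1)^3/\varphi(t)$. Since $\varphi(t)<1$, the ratio $\xi_3/\xi_1$ increases along it, so it is strictly convex. It passes through $(c_1,c_3)$ and, further to the right, through $(\frac1{1+t},\frac t{1+t})$. Equation \eqref{eq:chord} says exactly that the chord between these points has slope $s$. With $y=c_3/c_1$ we obtain
\begin{equation}\label{eq:bounds}
y<t<s,\qquad \frac{y^3}{\varphi(t)}<s<\frac{2t+1}{t+2}<1 .
\end{equation}

\emph{The horizontal moduli.} Put $R=(1+c_1)/(1+c_3)$. Since $e>0$, we have $R<(y+2)/(2y+1)$. Consider
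\[\rho=kyR=\frac{m_2/m_3+c_3}{1+c_3}\cdot\frac{1+c_1}{m_2/m_1+c_1}.\]
By \eqref{eq:bounds},
\[k<\frac{2t+1}{t(t+2)}<\frac{2y+1}{y(y+2)},\]
so $\rho<1$. This excludes both $m_1=m_3\le m_2$ and $m_2=m_3\le m_1$. By Lemma~\ref{lem:odd}(b), $m_1=m_2\le m_3/2$. Since $c_3<\frac12$, we get $\rho<\frac23$.

\emph{The vertical moduli.} By \eqref{eq:vert} and $s<1$ we have $w_1<w_3$. Since $k>1$, this forces $p_1<p_3$, so $w_3>p_3\ge2$. The vertical moduli are proportional to $e$ and the two numbers $c_i/(p_iw_i)$, of which the one for $i=1$ is larger. So Lemma~\ref{lem:odd}(b) gives $e=c_3/(p_3w_3)<c_3/4$. Hence
\[\varphi(t)=y^2R\,\frac{c_3+e}{c_1+e}<\frac54y^3R<\frac54\varphi(y).\]
With \eqref{eq:bounds} this gives $sR>\frac45$. Since $\varphi(t)/t^2$ is increasing, it also gives $(y/t)^2>\frac45$. Therefore
\[\rho=sR\,\frac yt>\Bigl(\frac45\Bigr)^{3/2}>\frac23 ,\]
a contradiction.
\end{proof}

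\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:eq}]
The three listed surfaces are Veech surfaces with cubic trace field by \cite{Ve} and \cite{KS}. Propositions \ref{prop:31}, \ref{prop:1111}, \ref{prop:211}, \ref{prop:22}, \ref{prop:4hyp} and \ref{prop:4odd} treat six of the seven components, and \cite{Wi} treats $\St(2,2)^{\mathrm{hyp}}$. This proves Theorem~\ref{thm:main}.

The two polygon curves are hyperelliptic. So the curve in Theorem~\ref{thm:eq} is the Kenyon-Smillie curve, and its family is given by \cite[Theorem 1.1]{CK}.
\end{proof}

\end{document}
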